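\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tG}{\widetilde{G}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ess}{Ess}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Gaps in the mod $p$ cohomology of finite groups of Lie type}
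\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the cohomology of a finite group of Lie type in its defining
characteristic is sparse. If $G$ is reductive over $\F_{p^r}$ with Coxeter
number $h$, then $H^d(G(\F_{p^r});\F_p)$ vanishes unless $d$ lies within
$7h(r\dim G+d/p)$ of a multiple of $p$. So the classical vanishing range, which
stops at a degree of order $p$, is followed by a sequence of gaps reaching up
to degrees of order $p^2$. We also prove that the total dimension of the
cohomology in degrees at most $Cp$ is bounded independently of $p$. For general
linear groups we calculate the first nonzero band of cohomology, and exhibit
classes in every even degree above $2(p-1)^2$.
\end{abstract}

\section{Introduction}

Let $q=p^r$. Quillen~\cite{Q} computed the cohomology of $GL_n\F_q$ at every
prime other than $p$. At $p$ itself the problem is still open: the ring
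\[ H^*(GL_n\F_q;\F_p) \]
has been calculated only in some cases with $n\leq4$ (see~\cite{LS} for a
list). The other finite groups of Lie type are no better understood. Even the
crudest question, that of the degrees in which the cohomology is nonzero, has
had no general answer beyond the first such degree.

This paper addresses that question for all Lie types, when $p$ is large compared
to the group. We find that the cohomology is almost always zero until the degree
is comparable to $p^2$, and that what little there is does not grow with $p$.

\subsection{Vanishing ranges}
The group $H^d(GL_n\F_q;\F_p)$ is known to vanish when:
\begin{enumerate}[(V1)]
\item $0<d<r(2p-3)$; \hfill Friedlander--Parshall~\cite{FP1}
\item $0<d<n+r(p-1)-2$ and $q\neq2$; \hfill Galatius--Kupers--Randal-Williams~\cite{GKRW}
\item $0<d<2n/3-1$ and $q=2$. \hfill Galatius--Kupers--Randal-Williams~\cite{GKRW}
\end{enumerate}
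The last two improve bounds of Quillen and Maazen. They matter when $n$ is large,
where Lahtinen and Sprehn~\cite{LS} have found classes in degrees linear in $n$,
and Wang~\cite{W} has shown that the slope in (V3) is optimal. When $p$ is large
the relevant range is (V1). Ranges of this kind in other types go back to
Quillen and Hiller~\cite{Hi}. Bendel, Nakano and Pillen~\cite{BNP,BNP2} located
the first nonzero group in many types, and Sprehn~\cite{S} constructed a nonzero
class in degree $r(2p-3)$ for every untwisted group with Coxeter number at most
$p$.

All of these ranges are initial intervals. Most are proved by showing that some
approximation to the cohomology is already zero, typically the torus invariants
in the cohomology of the associated graded group of a Sylow subgroup. That
approximation has no later gaps. For $GL_3\F_p$ it contains, in the usual
notation, the monomials $y_{12}^jy_{23}^jy_{13}^{p-1-j}$, and their products
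fill every even degree from $2p-2$ on. Our main theorem says that nearly all
such classes cancel.

\begin{thm}\label{main}
Let $G$ be a connected reductive group over $\F_q$, not a torus, and let $h$ be
the largest Coxeter number of a component of its root system. If
$H^d(G(\F_q);\F_p)\neq0$, then
\[ \dist(d,\,p\Z)\leq 7h\left(r\dim G+\frac dp\right). \]
If moreover $G$ has connected center, then
\[ \dist(d,\,2p\Z)\leq 21h^2\left(r\dim G+\frac dp\right). \]
\end{thm}

Fix the type of $G$ and $r$, and let $p$ grow. The cohomology is then confined
to bands around the multiples of $p$, the $k$th band having width $O(k)$. Among
the degrees below any bound which is $o(p^2)$, the proportion carrying
cohomology tends to zero. There is a version with coefficients
(Theorem~\ref{coefficients}). Our second theorem bounds the size of the bands.

\begin{thm}\label{bounded}
For all $N$ and $C$ there is a constant $B$ such that
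\[ \sum_{d\leq Cp}\dim H^d(G(\F_q);\F_p)\leq B \]
for every prime power $q=p^r$ and every connected reductive group $G$ over $\F_q$
with $r\dim G\leq N$.
\end{thm}

The approximation mentioned above gives only a bound polynomial in $p$. To our
knowledge, the phenomena of Theorems~\ref{main} and~\ref{bounded} could
previously be seen only in very small rank, where the cohomology is known
outright (as for $GL_3\F_p$ in~\cite{TY}).

For general linear groups we can be more precise, with much milder restrictions
on $p$.

\begin{thm}\label{gln}
\begin{enumerate}[(a)]
\item For every $q$, the group $H^{r(2p-3)}(GL_n\F_q;\F_p)$ is one-dimensional if
$2\leq n\leq p$, and zero if $n>p$.
\item Let $2\leq n\leq p-2$ and $0<d<4p-2n-3$. Then $H^d(GL_n\F_p;\F_p)$ is
one-dimensional for $d=2p-3$ and $d=2p-2$, and zero otherwise.
\item Let $3\leq n\leq p$. Then $H^d(GL_n\F_p;\F_p)\neq0$ for $d=2k(p-1)-2j$
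whenever $0\leq j\leq\min\{k-2,p-1\}$. In particular it is nonzero for every even
$d>2(p-1)^2$.
\end{enumerate}
\end{thm}

Sprehn~\cite{S} proved (a) when $p=2$ or $r=1$ and left the remaining case open;
for $n$ small compared to $p$, see also~\cite{BNP}. Part (c) shows that the bands
really do widen linearly, and that the order of magnitude $p^2$ at which the gaps
of Theorem~\ref{main} close cannot be improved.

\subsection{Outline}
In section~\ref{prelim} we fix notation and recall the filtration by which
Bendel, Nakano and Pillen pass from the finite group to the algebraic group and
its Frobenius kernel $G_1$.

Section~\ref{gaps} deduces Theorems~\ref{main} and~\ref{bounded} from two
propositions. The strategy is to resolve the trivial module, before applying the
filtration, by an analog of Cartan's Weil algebra. Its layers are the graded
pieces $\kk[\N]_j$ of the coordinate ring of the nilpotent cone, each tensored
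with a single Koszul complex which is perfect over $G_1$. (For Koszul complexes
of this kind over finite groups, see Benson and Carlson~\cite{BC}.) As a result
the $j$th layer can contribute only in degrees close to $2j$.

Section~\ref{cone} proves the two propositions. The first says that the $j$th
layer contributes nothing unless $2j$ is close to a multiple of $p$. It is a
characteristic $p$ relative of Harish-Chandra's bound~\cite{HC} on the
homogeneity of invariant distributions supported on $\N$. The second bounds the
contribution, using equivariant $D$-modules in the spirit of Hotta and
Kashiwara~\cite{HK}.

Section~\ref{glnsec} proves Theorem~\ref{gln}. It is independent of the other
sections and builds on the methods of~\cite{S}.

\subsection{Scope of the results}
The group $G$ need not be split, so unitary groups and the other Steinberg groups
are included. The constants in Theorem~\ref{main} are crude, and the theorem says
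nothing unless $p>14hr\dim G$. The constant in Theorem~\ref{bounded} is not made
explicit. We do not calculate the cohomology inside the bands, apart from
Theorem~\ref{gln}. In particular we do not know whether the dimensions occurring
in the $k$th band are eventually independent of $p$.

\section{From the finite group to the Frobenius kernel}\label{prelim}

\subsection{Notation}
Let $\kk=\overline{\F}_p$. Extending coefficients to $\kk$ does not change the
dimension of cohomology. Until section~\ref{glnsec}, and except where we deduce
the theorems of the introduction, $G$ is a nontrivial connected semisimple group
defined over $\F_p$, regarded as a group over $\kk$. Write $\g$ for its Lie
algebra, $N\geq3$ for its dimension, and $h\geq2$ for its largest Coxeter number.
We assume that
\begin{equation}\label{large}
p>14hN.
\end{equation}
Let $F$ be the Frobenius endomorphism, $\Gamma=G^F=G(\F_p)$, and $G_1=\ker F$.
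All $G$-modules are rational. A module on which $G_1$ acts trivially has the form
$F^*Y$ for a unique module $Y$. Note that $F^*Y$ and $Y$ have the same restriction
to $\Gamma$.

Fix an $F$-stable maximal torus $T$ inside an $F$-stable Borel subgroup. For a
dominant weight $\nu$, write $\Delta(\nu)$, $\nabla(\nu)$ and $L(\nu)$ for the
Weyl, induced and simple modules, and define $\nu^*$ by
$\nabla(\nu^*)=\Delta(\nu)^*$. We measure weights by
\[ |\mu|=\sum_{\alpha>0}|\langle\mu,\alpha^\vee\rangle|, \]
and for a finite-dimensional module $X$ we let $|X|$ be the largest norm of one
of its weights (zero if $X=0$). This norm is integer-valued and invariant under
the Weyl group, and $|F^*\mu|=p|\mu|$. For dominant $\mu$ it equals
$\langle\mu,2\rho^\vee\rangle$. Hence every root has norm at most $2(h-1)$.
Also, if $\lambda$ is a cocharacter whose dominant conjugate takes values at most
$c$ on the simple roots, then
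\begin{equation}\label{pairing}
|\langle\mu,\lambda\rangle|\leq\tfrac c2|\mu|\quad\text{for all weights }\mu.
\end{equation}

\subsection{Facts we shall use}
All of the following hold under~\eqref{large}.
\begin{enumerate}[(F1)]
\item The nilpotent cone $\N\subset\g$ has graded coordinate ring
$\kk[\N]=\kk[\g]/(f_1,\dots,f_\ell)$, where the $f_i$ are a regular sequence of
homogeneous invariants whose degrees satisfy $\sum(2d_i-1)=N$ \cite[\S7]{J2}.

\item There are finitely many nilpotent orbits, and the orbit of $e$ has tangent
space $[\g,e]$ at $e$. Each orbit has a representative $e$ for which there are a
set $J$ of simple roots and a cocharacter $\lambda$ of $T$ with the following
properties. We have $\langle\alpha,\lambda\rangle\in\{0,2\}$ for $\alpha\in J$,
and $e$ is a sum of root vectors for roots $\beta\in\Z J$ with
$\langle\beta,\lambda\rangle=2$. The dominant conjugate of $\lambda$ takes values
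at most 2 on the simple roots. Finally, $[\g,e]$ contains all the positive weight
spaces of $\lambda$. This is Bala--Carter theory; see~\cite[Ch.~5]{Ca}
and~\cite[\S\S2--5]{J2}.

\item The algebra $H^*(G_1,\kk)$ is $F^*\kk[\N]$, with $\kk[\N]_j$ in degree $2j$.
For finite-dimensional $X$, $H^*(G_1,X)$ is a finitely generated module over it.
If $H^*(G_1,\nabla(\nu))\neq0$, then $\nu=w\rho-\rho+p\mu$ for some $w$ in the
Weyl group and some $\mu$ in the weight lattice. See~\cite{FP2,AJ}
and~\cite[II.12]{J1}.

\item There is a $G$-equivariant spectral sequence starting from
$F^*\Sym^a(\g^*)\otimes H^b(\g,X)$, in total degree $2a+b$, and converging to
$H^*(G_1,X)$ (\cite{FP2}, \cite[I.9.20]{J1}). Consequently
\begin{equation}\label{G1weights}
|H^i(G_1,X)|\leq|X|+2hpi.
\end{equation}

\item The group $\Ext^m_G(\Delta(\nu),\nabla(\mu))$ is $\kk$ if $m=0$ and
$\mu=\nu$, and is zero otherwise. If $|\mu|+h\leq p$, then $L(\mu)=\nabla(\mu)$
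\cite[II.4.13, II.5.6]{J1}.

\item The $G\times G$-module $\kk[G]$ has an exhaustive ascending filtration whose
factors are the modules $\nabla(\nu)\boxtimes\nabla(\nu^*)$, one for each dominant
$\nu$ \cite[II.4.20]{J1}.
\end{enumerate}

\begin{lemma}\label{extbound}
If $Y$ is finite-dimensional and $\Ext^m_G(\Delta(\nu),Y)\neq0$, then
$|\nu|+2m\leq|Y|$.
\end{lemma}

\begin{proof}
We may take $Y=L(\mu)$. By (F5), either $m=0$ and $\mu=\nu$, or else
$\Ext^{m-1}_G(\Delta(\nu),L(\mu'))\neq0$ for a composition factor $L(\mu')$ of
$\nabla(\mu)/L(\mu)$. Since $|\mu'|\leq|\mu|-2$, we finish by induction on $m$.
\end{proof}

The next lemma is the method of~\cite{BNP}, stated for complexes. We write $\HH$
for hypercohomology.

\begin{lemma}\label{bnp}
Let $\mathcal Z$ be a bounded complex of $G$-modules. Then
\[ \dim\HH^t(\Gamma,\mathcal Z)\leq\sum_{\nu\text{ dominant}}
\dim\HH^t\big(G,\mathcal Z\otimes\nabla(\nu)\otimes F^*\nabla(\nu^*)\big). \]
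The term indexed by $\nu$ is at most
$\sum_{i+m=t}\dim\Ext^m_G(\Delta(\nu),Y_{\nu,i})$, where
$F^*Y_{\nu,i}=\HH^i(G_1,\mathcal Z\otimes\nabla(\nu))$.
\end{lemma}

\begin{proof}
By Lang's theorem, $g\mapsto gF(g)^{-1}$ identifies $G/\Gamma$ with $G$. In
particular $G/\Gamma$ is affine, so induction from $\Gamma$ is exact, and
$\HH^*(\Gamma,\mathcal Z)=\HH^*(G,\mathcal Z\otimes\kk[G/\Gamma])$. By (F6), the
module $\kk[G/\Gamma]$ is filtered with factors
$\nabla(\nu)\otimes F^*\nabla(\nu^*)$. This gives the first statement. The second
comes from the Lyndon--Hochschild--Serre spectral sequence for $G_1\leq G$.
\end{proof}

We shall need a weak form of the classical vanishing range.

\begin{lemma}\label{low}
$H^t(\Gamma,\kk)=0$ for $0<t\leq N+1$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{bnp} with $\mathcal Z=\kk$. The term $\nu=0$ is $H^t(G,\kk)=0$.
Suppose the term $\nu$ is nonzero. By Lemma~\ref{extbound} and~\eqref{G1weights},
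$p|\nu|\leq|\nu|+2hp(N+1)$, so $|\nu|\leq4hN$. Write $\nu=w\rho-\rho+p\mu$ as in
(F3). Since $w\rho-\rho$ is a sum of at most $N$ roots, $p|\mu|\leq6hN<p$, and
therefore $\mu=0$. As $\nu$ is dominant, $\nu=0$.
\end{proof}

\section{The gaps}\label{gaps}

Here are the two statements about the nilpotent cone on which everything rests.
Their proofs occupy section~\ref{cone}.

\begin{prop}\label{homogeneity}
Let $X$ be a finite-dimensional $G$-module with
$H^*(G_1,\kk[\N]_j\otimes X)\neq0$. Then
\[ \dist(2j,p\Z)\leq 2hN+|X|. \]
If $G$ is adjoint, then also $\dist(j,p\Z)\leq2h(2hN+|X|)$.
\end{prop}

\begin{prop}\label{liebound}
Fix the root datum of $G$, a dominant weight $\nu$ and a constant $C$. Then
\[ \sum_{j\leq Cp}\dim H^*(\g,\kk[\N]_j\otimes\nabla(\nu)) \]
is bounded independently of $p$.
\end{prop}

For example, if $G=SL_2$ then $\kk[\N]_j=\nabla(2j)$, which has $G_1$-cohomology
only for $2j\equiv0,-2\pmod p$. In higher rank $\kk[\N]_j$ has many composition
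factors with nonzero cohomology, and the propositions express a cancellation
among them.

\subsection{A Koszul complex}
Put $M=F^*\g^*$, a module of dimension $N$. By (F3), $H^1(G_1,\kk)=0$ and
$H^2(G_1,\kk)=M$. By (F5), $H^3(G,\g)=0$. So in the Lyndon--Hochschild--Serre
spectral sequence for $\Ext^*_G(M,\kk)$ the identity map $M\to H^2(G_1,\kk)$
survives, to a class $\eta\in\Ext^2_G(M,\kk)$. Represent $\eta$ by an exact
sequence
\[ 0\to\kk\to P^0\to P^1\to P^2\to0,\qquad P^2=M. \]
Let $P$ be the complex $P^0\to P^1\to P^2$, and let $u\in P^0$ be the image of 1.

Let $Q=P\oplus M[-1]$, where the second summand lies in degree 1 and the
differential sends $\xi\in M[-1]$ to its copy $\xi'\in P^2$. The cohomology of $Q$
is $\kk u$ in degree 0 and $M$ in degree 1. Using graded symmetric powers, define
\[ \K=\Sym^NQ=\bigoplus_{t=0}^N\Sym^{N-t}P\otimes\Lambda^tM[-t]. \]
Since $N<p$, the functors $\Sym^m$ for $m\leq N$ are summands of tensor powers and
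commute with cohomology. Hence $H^t(\K)\cong\Lambda^tM$, and
$u^m:\kk\to\Sym^mP$ is a quasi-isomorphism for $m\leq N$. The differential of
$\K$ is $d_P+d'$, where $d_P$ preserves $t$ and the derivation
$d':\xi\mapsto\xi'$ lowers $t$ by one.

\begin{lemma}\label{koszul}
Let $X$ be a finite-dimensional $G$-module. The group $\HH^i(G_1,\K\otimes X)$
vanishes unless $0\leq i\leq N$ and $H^*(G_1,X)\neq0$. Its weights have norm at
most $|X|+2hpN$.
\end{lemma}

\begin{proof}
Filter $\K$ by $t$. For any finite-dimensional $G_1$-module $X$ we get a spectral
sequence from $\Lambda^*M\otimes H^*(G_1,X)$ to $\HH^*(G_1,\K\otimes X)$. Under the
quasi-isomorphisms $u^m$, the multiplication map
$M\otimes\Sym^{m}P\to\Sym^{m+1}P[2]$ represents $\eta$, up to sign. So the first
differential is the Koszul differential for the action of $M=H^2(G_1,\kk)$, and the
next page is $\Tor^{\Sym M}_*(\kk,H^*(G_1,X))$. This is finite-dimensional, by (F3).

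Letting $X$ run through the simple modules, we see that a minimal injective
resolution of $\K$ over $G_1$ is bounded. It is exact above degree $N$. Injective
$G_1$-modules are projective, so the exact tail splits off, and $\K$ is
quasi-isomorphic to a complex of injectives in degrees $0,\dots,N$. The same is
then true of $\K\otimes X$, which gives the bound on $i$.

The other assertions follow from~\eqref{G1weights} and the fact that
$\HH^i(G_1,\K\otimes X)$ is filtered by subquotients of the modules
$\Lambda^tM\otimes H^{i-t}(G_1,X)$.
\end{proof}

\subsection{A Weil complex}
Now we restrict to the finite group, where $M$ becomes isomorphic to $\g^*$.

\begin{lemma}\label{weil}
For every $\kk\Gamma$-module $V$,
\[ \dim H^d(\Gamma,V)\leq\sum_{j\geq0}
\dim\HH^{d-2j}(\Gamma,\K\otimes\kk[\N]_j\otimes V). \]
\end{lemma}

\begin{proof}
Place $\kk[\N]_j$ in degree $2j$. For $\xi\in M$, write $\xi''$ for the
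corresponding element of $\g^*=\kk[\N]_1$; this assignment is $\Gamma$-equivariant.
Let $\delta$ be the $\kk[\N]$-linear derivation of $\Sym(Q)\otimes\kk[\N]$ which
kills $P$ and sends $\xi\in M[-1]$ to $u\otimes\xi''$. It has degree one and
preserves the symmetric degree in $Q$. Checking on generators, it has square zero
and anticommutes with $d_P+d'$. So
\[ \mathcal W=\big(\K\otimes\kk[\N],\ d_P+d'+\delta\big) \]
is a complex of $\kk\Gamma$-modules. Its filtration by $j$ is finite in each degree,
with layers $\K\otimes\kk[\N]_j[-2j]$. It therefore suffices to show that $\kk$ is a
summand of $\mathcal W$ in the derived category.

Filter $\mathcal W$ by $t$ instead. The cohomology of $d_P$ is
$\bigoplus_t u^{N-t}\Lambda^tM\otimes\kk[\N]$. On this, $d'$ induces zero, since it
raises the degree in $P$, and $\delta$ induces the Koszul differential. So the next
page is $\Tor^{\kk[\g]}_*(\kk,\kk[\N])$. By (F1) it is an exterior algebra on
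invariant classes of total degrees $2d_i-1$. Thus $H^0(\mathcal W)=\kk$, and
$\tau_{\geq1}\mathcal W$ is an iterated extension of objects $\kk[-i]$ with
$1\leq i\leq N$. Maps $\kk[-i]\to\kk[1]$ form the group $H^{i+1}(\Gamma,\kk)$, which
is zero by Lemma~\ref{low}. So the triangle
$\kk\to\mathcal W\to\tau_{\geq1}\mathcal W\to\kk[1]$ splits.
\end{proof}

\begin{rem}
The complex $\mathcal W$ extends to $G$ if we use $F^*\kk[\N]$, but it does not
extend with $\kk[\N]$ untwisted. Each layer, however, extends in both ways. We shall
use the untwisted extension, on which $G_1$ acts nontrivially. This is the source of
the gaps.
\end{rem}

\subsection{Proof of the main theorems}

\begin{thm}\label{coefficients}
Let $V$ be a finite-dimensional $G$-module with $H^d(\Gamma,V)\neq0$, and put
$x=N+d/p+|V|$. Then $\dist(d,p\Z)\leq7hx$. If $G$ is adjoint, then
$\dist(d,2p\Z)\leq21h^2x$.
\end{thm}

\begin{proof}
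Define $Y_{\nu,i,j}$ by
\[ F^*Y_{\nu,i,j}=\HH^i\big(G_1,\K\otimes\kk[\N]_j\otimes V\otimes\nabla(\nu)\big). \]
Lemmas~\ref{weil} and~\ref{bnp} give
\begin{equation}\label{master}
\dim H^d(\Gamma,V)\leq\sum_\nu\ \sum_{2j+i+m=d}
\dim\Ext^m_G(\Delta(\nu),Y_{\nu,i,j}).
\end{equation}
Consider a nonzero term, and write $Y=Y_{\nu,i,j}$. Lemma~\ref{koszul} shows that
$0\leq i\leq N$ and
\[ p|Y|\leq2hpN+2hj+|V|+|\nu|. \]
Lemma~\ref{extbound} shows that $|\nu|+2m\leq|Y|$. Since $2j\leq d$, we get
$(p-1)|Y|\leq2hpN+hd+|V|$, and so
\begin{equation}\label{Ybound}
|\nu|+2m+|V|\leq|Y|+|V|\leq3hx.
\end{equation}
In particular,
\[ 0\leq d-2j=i+m\leq N+\tfrac32hx\leq2hx. \]

By Lemma~\ref{koszul} again, Proposition~\ref{homogeneity} applies to
$X=V\otimes\nabla(\nu)$. By~\eqref{Ybound}, $2hN+|X|\leq5hx$. Hence
$\dist(2j,p\Z)\leq5hx$, and in the adjoint case $\dist(2j,2p\Z)\leq20h^2x$.
Adding $2hx$ gives both assertions.
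\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G$ be reductive over $\F_q$. If $p\leq14hr\dim G$, both inequalities hold for
every $d$, so assume otherwise. The derived group $G'$ has $G'(\F_q)$ of index prime
to $p$ in $G(\F_q)$, so restriction to it is injective on cohomology. It is the group
of $\F_p$-points of the Weil restriction of $G'$, a semisimple group of dimension at
most $r\dim G$ with the same $h$. Now apply Theorem~\ref{coefficients} with $V=\kk$.

If $G$ has connected center, then $G(\F_q)\to G_{\mathrm{ad}}(\F_q)$ is onto by Lang's
theorem, and its kernel has order prime to $p$. It therefore induces an isomorphism
on cohomology, and we use the Weil restriction of $G_{\mathrm{ad}}$ instead.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
As above, we may assume that $G$ is semisimple over $\F_p$. There are finitely many
root data of bounded dimension, and finitely many such groups for each $p$. So we may
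fix the root datum and assume that $p$ is large.

Take $V=\kk$ and $d\leq Cp$ in~\eqref{master}. By~\eqref{Ybound}, the nonzero terms
have $|\nu|\leq|Y_{\nu,i,j}|\leq3h(N+C)$. So $\nu$ ranges over a finite set which does
not depend on $p$. For large $p$, (F5) shows that all composition factors of
$Y_{\nu,i,j}$ are induced modules, and hence that
\[ \sum_m\dim\Ext^m_G(\Delta(\nu),Y_{\nu,i,j})\leq\dim Y_{\nu,i,j}. \]
Recall that $i\leq N$ and $H^*(\K)=\Lambda^*M$. By (F4), the right side is therefore at
most a constant, depending only on $N$, times
$\dim H^*(\g,\kk[\N]_j\otimes\nabla(\nu))$. Sum over $\nu$, $i$ and $j$, and apply
Proposition~\ref{liebound}.
\end{proof}

\section{Cohomology of the nilpotent cone}\label{cone}

Both proofs in this section use the Cartier isomorphism~\cite[Thm.~7.2]{Ka}. If $A\to R$
is a smooth injection of smooth $\kk$-algebras, it is a natural isomorphism
\[ H^i(\Omega^\bullet_{R/A})\cong\Omega^i_{R^p/A^p}\otimes_{A^p}A, \]
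where $A^p$ and $R^p$ are the subrings of $p$th powers.

\subsection{Homogeneity}
We prove Proposition~\ref{homogeneity}. The idea is to find a transversal slice on
which the cohomology is concentrated at one point. There it can be computed both from
functions and from local cohomology. The first computation bounds its weights from
below, and the second from above.

\begin{proof}[Proof of Proposition~\ref{homogeneity}]
Let $\tG=G\times\Gm$ act on $\g$ by $(g,t)\cdot v=t^{-1}\Ad(g)v$, and let $A=\kk[\g]$.
Make $\cF=\kk[\N]\otimes X$ a $\tG$-equivariant $A$-module by letting $t\in\Gm$ act on
$\kk[\N]_{j'}\otimes X$ as $t^{j'-j}$. Then
\[ H^*(\tG_1,\cF)=\bigoplus_{j'\equiv j\bmod p}H^*(G_1,\kk[\N]_{j'}\otimes X)\neq0. \]
Each $H^m(\tG_1,\cF)$ is a finitely generated $A^p$-module with a compatible action of
$G$, and is killed by the $f_i^p$. So its support is a union of nilpotent orbits. Let
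$Z$ be the union of these supports, and let $\cO\subset Z$ be an orbit of maximal
dimension. Choose $e\in\cO$, $J$ and $\lambda$ as in (F2).

\smallskip\noindent\emph{Step 1: the slice.}
The cocharacter $\gamma(t)=(\lambda(t),t^2)$ of $\tG$ fixes $e$. If $G$ is adjoint,
define a cocharacter $\lambda'$ of $T$ by
$\langle\alpha,\lambda'\rangle=\frac12\langle\alpha,\lambda\rangle$ for $\alpha\in J$,
and $\langle\alpha,\lambda'\rangle=0$ for the other simple roots. Then
$\gamma'(t)=(\lambda'(t),t)$ also fixes $e$. Statements about $\gamma'$ are to be
ignored when $G$ is not adjoint.

Let $\mathfrak s$ be a complement to $[\g,e]$ which is stable under $\gamma$ and
$\gamma'$, and put $S=e+\mathfrak s$. The weights of $\lambda$ on $\mathfrak s$ are at
most zero. So the coordinates on $S$ have $\gamma$-weights at least 2, and $\gamma$
contracts $S$ to $e$. Their $\gamma'$-weights have absolute value at most $h$.

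The action map $\pi:\tG\times S\to\g$ is smooth at $(1,e)$. By equivariance and
contraction, it is smooth everywhere. We claim that $S\cap Z=\{e\}$. Indeed, if
$s\in S\cap Z$, then $e$ lies in the closure of the orbit of $s$, so $s\in\cO$ by
maximality. But $e$ is isolated in $S\cap\cO$ by transversality, and contraction then
forces $s=e$.

\smallskip\noindent\emph{Step 2: a complex on the slice.}
Let $R=\kk[\tG\times S]$, an $A$-algebra via $\pi$, and form the relative de Rham complex
and its invariants
\[ D^\bullet=\Omega^\bullet_{R/A}\otimes_A\cF,\qquad C^\bullet=(D^\bullet)^{\tG}. \]
Here $\tG$ acts on $\tG\times S$ by left translation. We show that $H^*(C)$ is nonzero,
and that as a $\kk[S]^p$-module it is supported at $e$.

Each $D^i$ is an equivariant $R$-module, so $D^i\cong\kk[\tG]\otimes C^i$, and $C^i$ is the
restriction of $D^i$ to $1\times S$. In particular $D^i$ is injective over $\tG_1$. The
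differential is $R^p$-linear, and so
\[ \HH^*(\tG_1,D)=H^*(D^{\tG_1})=\kk[\tG]^p\otimes H^*(C). \]
On the other hand, the terms and the cohomology of $\Omega^\bullet_{R/A}$ are flat over
$A$. The Cartier isomorphism thus gives
$H^i(D)=\Omega^i_{R^p/A^p}\otimes_{A^p}\cF$. The first factor is flat over $A^p$, and
$\tG_1$ acts trivially on it. We obtain a first quadrant spectral sequence of
$R^p$-modules
\[ E_2^{m,i}=\Omega^i_{R^p/A^p}\otimes_{A^p}H^m(\tG_1,\cF)\ \Longrightarrow\
\kk[\tG]^p\otimes H^{m+i}(C). \]
Its terms are supported on $\pi^{-1}(Z)=\tG\times\{e\}$, so $H^*(C)$ is supported at $e$.
Now localize at $(1,e)$, and take the least $m$ for which $H^m(\tG_1,\cF)$ is nonzero at
$e$. The localized $E_2^{m,0}$ is nonzero by faithful flatness. All earlier columns are
zero, so it survives. Hence $H^*(C)\neq0$.

\smallskip\noindent\emph{Step 3: the weights are divisible by $p$.}
Let $\Gm$ act on $\tG\times S$ by $t\cdot(g,s)=(g\gamma(t)^{-1},\gamma(t)s)$. This action
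preserves $\pi$ and commutes with $\tG$. So it acts on $D$ through the first factor, and
on $C$. Its derivative is the Lie derivative along a $\tG$-invariant vector field $v$
tangent to the fibers of $\pi$, and this equals $d\iota_v+\iota_vd$. Hence the derivative
is zero on $H^*(C)$, which means that the weights of $H^*(C)$ are divisible by $p$. The
same holds for the commuting action defined by $\gamma'$.

\smallskip\noindent\emph{Step 4: the weights are small.}
On $\tG$-invariants, the action just defined agrees with its composite with left
translation by $\gamma(t)$. This composite preserves $1\times S$, and acts on $S$ and $\cF$
by $\gamma(t)$. The restriction of $\Omega^1_{R/A}$ to $1\times S$ is a graded projective,
hence free, $\kk[S]$-module. Its fiber at $e$ is dual to the stabilizer
$\tilde{\mathfrak z}$ of $e$ in $\operatorname{Lie}\tG$. So, as a $\kk[S]$-module,
\[ C\cong\bar R\otimes E,\qquad\text{where}\quad
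\bar R=\kk[S]/(f_1,\dots,f_\ell),\quad E=\Lambda^*\tilde{\mathfrak z}^*\otimes X. \]
The $\gamma$- and $\gamma'$-weights of $C$ are those of $\bar R\otimes E$, shifted by $-2j$
and $-j$ respectively. Put $b=2(h-1)N+|X|$. By~\eqref{pairing}, the $\gamma$-weights of $E$
lie in $[-b,b]$, and its $\gamma'$-weights lie in $[-b/2,b/2]$.

Take a nonzero homogeneous class in $H^*(C)$, with weights $w-2j$ and $w'-j$. By Step 3,
\[ w\equiv2j\quad\text{and}\quad w'\equiv j\pmod p. \]
Since $\bar R$ is nonnegatively graded by $\gamma$, we have $w\geq-b$.

For the upper bound, let $\mathfrak m$ be the ideal of $e$ in $\kk[S]^p$. By Step 2, the
cohomology of $C$ is $\mathfrak m$-torsion, so $R\Gamma_{\mathfrak m}(C)\simeq C$. Therefore
$w$ is also a $\gamma$-weight of $H^*_{\mathfrak m}(\bar R)\otimes E$. The local cohomology
of the polynomial ring $\kk[S]$ has no positive weights. The $f_i$ remain a regular sequence
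on $\kk[S]$, since $\pi$ is flat, and $f_i$ has $\gamma$-weight $2d_i$. Using their Koszul
complex, we see that the weights of $H^*_{\mathfrak m}(\bar R)$ are at most
$2\sum d_i\leq2N$. Thus
\[ |w|\leq b+2N=2hN+|X|, \]
which is the first assertion.

Finally, a monomial of $\bar R$ occurring in a representative of our class has
$\gamma$-weight at most $w+b\leq2b+2N$. It is therefore a product of at most $b+N$
coordinates. Hence $|w'|\leq h(b+N)+b/2\leq2h(2hN+|X|)$, which is the second assertion.
\end{proof}

\subsection{Boundedness}
For Proposition~\ref{liebound}, we compare Lie algebra cohomology with the de Rham
cohomology of one fixed variety. See~\cite{HTT} for the theory of $D$-modules.

\begin{proof}[Proof of Proposition~\ref{liebound}]
Take the split form of $G$ over $\Z$, with its module $\nabla(\nu)$, and take the $f_i$ with
rational coefficients. Let $R\subset\C$ be a subring in which enough primes are inverted.
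Then the $f_i$ are a regular sequence in $R[\g]$, and their quotient $R[\N]$ is flat over $R$
and specializes to $\kk[\N]$. Let $\mathcal D_R$ be the Weyl algebra on $\g_R$. We grade it so
that linear functions have degree 2 and partial derivatives have degree $-2$.

\smallskip\noindent\emph{Step 1: a complex of $\mathcal D$-modules.}
Put $\cF_R=R[\N]\otimes\nabla(\nu)$. Regard $\xi\in\g_R$ as the vector field by which it acts on
$R[\g]$. The formula $\xi(f\otimes P)=\xi f\otimes P+f\otimes\xi P$ defines an action of $\g_R$ on
$\cF_R\otimes_{R[\g]}\mathcal D_R$ by right $\mathcal D_R$-module maps. Let $\mathcal C_R$ be the
Chevalley--Eilenberg cochain complex of this action. It is a perfect complex of graded right
$\mathcal D_R$-modules, because $\cF_R$ has a Koszul resolution. For any homomorphism $R\to\kk$,
\begin{equation}\label{specialize}
\mathcal C_R\otimes^L_{\mathcal D_R}\kk[\g]\simeq
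C^\bullet(\g,\kk[\N]\otimes\nabla(\nu)).
\end{equation}

\smallskip\noindent\emph{Step 2: a variety.}
Work over $\C$. For each nilpotent orbit $\cO=G/Z_G(e)$, normalize $\overline\cO$ in the finite
cover $G/Z_G(e)^\circ$. The group $\Gm$ acts on this cover by right translation by $\lambda(t)$,
which lifts multiplication by $t^2$. Take a $\Gm$-equivariant resolution of the normalization,
which is an isomorphism over the smooth locus. Let $\phi:Y\to\g$ be the disjoint union of these
resolutions over all orbits. It is a proper map from a smooth variety. Its direct image is, up to
shifts, the perfect complex of graded right $\mathcal D_\C$-modules
\[ \mathcal P_\C=R\Gamma(Y,\Omega^\bullet_Y\otimes\phi^*\mathcal D_\C). \]
We claim that $\mathcal C_\C$ lies in the thick subcategory generated by the grading shifts of
$\mathcal P_\C$.

The group $G$ acts on $\mathcal C_\C$. The derivative of this action differs from the
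$\g$-action of Step 1 by right multiplication by vector fields, and the action of Step 1 is
null-homotopic on the Chevalley--Eilenberg complex. So the cohomology modules of
$\mathcal C_\C$ are strongly equivariant coherent $\mathcal D$-modules. They are supported on
$\N$, which has finitely many orbits. Hence they are holonomic, and each composition factor is
the minimal extension of an equivariant connection on an orbit (compare \cite[Thm.~11.6.1]{HTT}
and~\cite{HK}). Such a connection becomes trivial on $G/Z_G(e)^\circ$. By the decomposition
theorem~\cite{BBD}, each composition factor is therefore a retract of a cohomological shift of
$\mathcal P_\C$, if we ignore the grading.

The socle filtration of a graded holonomic module is stable under $\Gm$, so it consists of graded
submodules. Each of its layers $L$ is an ungraded retract of a finite sum of cohomological shifts
of $\mathcal P_\C$, say $\mathrm{id}_L=\beta\alpha$. Morphisms between perfect graded complexes are
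finite sums of homogeneous ones, and taking degree zero parts gives
$\mathrm{id}_L=\sum_m\beta_{-m}\alpha_m$. So $L$ is a graded retract of a finite sum of
cohomological and grading shifts of $\mathcal P_\C$. This proves the claim.

\smallskip\noindent\emph{Step 3: reduction modulo $p$.}
Choose a finitely generated regular subring $R\subset\C$ over which $Y$, $\phi$ and the
$\Gm$-action are defined, with $Y_R$ smooth and $\phi$ proper. Each $R\Gamma(Y_R,\Omega^i)$ is a
perfect complex of graded $R[\g]$-modules, whose formation commutes with base change. Hence
$\mathcal P_\C$ descends to a perfect complex $\mathcal P_R$, and
$\mathcal P_R\otimes^L_{\mathcal D_R}\kk[\g]$ computes the de Rham cohomology of $Y_\kk$.

The claim of Step 2 involves finitely many cones and retracts, and morphisms between perfect
complexes commute with filtered colimits of rings. So after enlarging $R$, the claim holds over
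$R$. For all but finitely many $p$ there is a homomorphism $R\to\kk$. By~\eqref{specialize}, there
are integers $m_1,\dots,m_s$, independent of $p$, such that
\[ \dim H^*(\g,\kk[\N]_j\otimes\nabla(\nu))\leq
\sum_{a=1}^s\dim H^*_{\mathrm{dR}}(Y_\kk)_{2j+m_a}. \]

The Cartier isomorphism multiplies the grading by $p$. So $H^*_{\mathrm{dR}}(Y_\kk)_m$ is zero
unless $m=pc$ for an integer $c$, and then it has dimension at most
$\sum_i\dim H^*(Y_\kk,\Omega^i)_c$. By perfectness over $R[\g]$, this last number is bounded
independently of $p$ for each $c$, and is zero for $c$ below a bound independent of $p$. For
$j\leq Cp$ and large $p$ we have $c\leq2C+1$. The proposition follows.
\end{proof}

\section{General linear groups}\label{glnsec}

In this section $p$ is odd, $n\geq3$, and cohomology has coefficients in $\kk$; we no longer
assume~\eqref{large}. The cases $p=2$ and $n=2$ of Theorem~\ref{gln} are contained
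in~\cite{S}.

Let $U_n$ and $T$ be the unitriangular and diagonal subgroups of $GL_n\F_q$. Let $K\leq U_n$ be the
hook subgroup, whose off-diagonal entries lie in the first row and last column. Its center $Z$ is the
$(1,n)$ root subgroup, and $K/Z=E\oplus E^*$ with $E=\F_q^{n-2}$. We use the following results
from~\cite{S}.
\begin{enumerate}[(S1)]
\item $H^{r(2p-3)}(GL_n\F_q)\neq0$ for $n\leq p$.
\item In degree $r(2p-3)$, restriction from $GL_n\F_q$ to $K$ is injective. Restriction to the first
row subgroup, or to the last column subgroup, is zero.
\item $H^d(U_m)^T=0$ for $0<d<r(2p-3)$ and all $m$.
\end{enumerate}
We also use Quillen's lemma~\cite[Lem.~16]{Q}: if $a_i\geq0$ and $\sum_{i=0}^{r-1}p^ia_i$ is a positive
multiple of $q-1$, then $\sum a_i\geq r(p-1)$, with equality only if every $a_i=p-1$.

The multiplicative monoid $\F_q\times\F_q$ acts on $U_n$ and $K$ by endomorphisms: $(a,b)$ scales the
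off-diagonal entries in the first row by $a$ and those in the last column by $b$. Its monoid algebra over
$\kk$ is semisimple. Write $\Ess$ for the exact functor taking the eigenspace of the character
$(ab)^{q-1}$. This consists of the elements fixed by $(\F_q^\times)^2$ and killed by both of the
idempotents $(0,1)$ and $(1,0)$.

\subsection{The lowest degree}

\begin{proof}[Proof of Theorem~\ref{gln}(a)]
Put $d=r(2p-3)$. By (S2), $H^d(GL_n\F_q)$ embeds in $(\Ess H^d(K))^{GL(E)}$. Consider the spectral sequence
\[ E_2=H^*(Z)\otimes H^*(E\oplus E^*)\Rightarrow H^*(K). \]
Here $H^*(Z)$ has exterior and polynomial generators $x_i$ and $y_i$, for $0\leq i<r$, on which $(a,b)$ acts
by $(ab)^{p^i}$. Likewise $H^1(E\oplus E^*)=\bigoplus_i(E_i\oplus E_i^*)$, where $E_i$ is the $i$th Frobenius
twist of $E\otimes_{\F_q}\kk$. We have $d_2y_i=0$ and $d_2x_i=\pm\omega_i$, where
$\omega_i\in E_i\otimes E_i^*$ is the canonical element.

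By Quillen's lemma, a monomial in $\Ess E_2$ has at least $r(p-1)$ factors from the first row and at least
$r(p-1)$ from the last column, where $x_i$ and $y_i$ count toward both. Its degree is the sum of these two
counts, minus the number of factors $x_i$, plus the number of polynomial factors from $H^*(E\oplus E^*)$. So
$\Ess E_2$ vanishes below degree $d$, and in degree $d$ it is
\[ \bigoplus_{(s_i)}\ \bigotimes_{i=0}^{r-1}x_iy_i^{p-2-s_i}\otimes\Lambda^{s_i}E_i\otimes\Lambda^{s_i}E_i^*,
\qquad 0\leq s_i\leq\min\{p-2,n-2\}. \]
No differential lands in degree $d$, so $\Ess E_\infty$ in that degree is a submodule of $\ker d_2$.

By Steinberg's theorems, $\bigotimes_i\Lambda^{s_i}E_i$ is a simple $GL(E)$-module. So the invariants in the
summand $(s_i)$ are spanned by $\prod_ix_iy_i^{p-2-s_i}\omega_i^{s_i}$. The images of these elements under $d_2$
involve different monomials in the $y_i$, so the nonzero images are linearly independent. Since $s_i+1<p$, we have
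$\omega_i^{s_i+1}=0$ only when $s_i=n-2$. Thus the invariant part of $\ker d_2$ is one-dimensional when $n\leq p$,
and zero when $n>p$. Now use (S1).
\end{proof}

\subsection{The first gap}
Here we enlarge the center of $K$, a device of Huebschmann and Kropholler developed by Leary~\cite{Le}.

\begin{proof}[Proof of Theorem~\ref{gln}(b)]
Let $r=1$ and $D=4p-2n-3$. We first claim that, for $d<D$, the group $\Ess H^d(K)$ vanishes unless $d$ is $2p-3$ or
$2p-2$, and that in those degrees it is at most one-dimensional with trivial $T$-action.

Let $\widetilde K$ be the central product of $K$ and $\Z/p^\infty$ along $Z$. The actions of $T$ and of the monoid extend
to it by Teichm\"uller lifts. We have $H^*(\Z/p^\infty)=\kk[y]$ and $\widetilde K/K\cong\Z/p^\infty$. Represent the
degree 2 generator for this quotient by a normalized cocycle which is an eigenvector. The cone of multiplication by it on
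the cochains of $\widetilde K$ maps to the cochains of $K$, and the Hochschild--Serre filtration shows that this map is a
quasi-isomorphism. So there is an equivariant exact sequence
\begin{equation}\label{gysin}
H^d(\widetilde K)\to H^d(K)\to H^{d-1}(\widetilde K)\otimes\kk y.
\end{equation}

The central extension for $\widetilde K$ has a spectral sequence with $E_3=\kk[y]\otimes H^*(E\oplus E^*)$ and
\[ d_3y=\pm\theta,\qquad\theta=\beta\omega_0=\sum_{1<i<n}(y_{1i}x_{in}-x_{1i}y_{in}). \]
Multiplication by $\theta$ makes $H^*(E\oplus E^*)$ into the Koszul complex of a regular sequence. Its cohomology is spanned
by $v=\prod_ix_{1i}x_{in}$. Give the generators from the first row bidegree $(1,0)$, those from the last column bidegree
$(0,1)$, and $y$ bidegree $(1,1)$. Then $d_3$ preserves bidegree.

The left term of~\eqref{gysin} contributes to $\Ess$ through bidegrees $(a,b)$ with $a$ and $b$ positive multiples of $p-1$.
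The right term contributes through those with $a+1$ and $b+1$ positive multiples of $p-1$. If $a$ or $b$ is at least $2p-3$,
the degree is at least $2(2p-3)-(n-2)\geq D$. So only bidegree $(m,m)$ matters, with $m=p-1$ on the left and $m=p-2$ on the
right.

In this bidegree all powers of $y$ have exponent less than $p$. Hence $E_4$ consists of the class $y^{m-n+2}v$, of degree $2m$,
together with classes not involving $y$. The latter have $2m$ factors, at most $2(n-2)$ of them exterior. So they have degree at
least $4m-2n+4$, and they contribute to $H^d(K)$ only for $d\geq D$. What remains contributes to degrees $2p-2$ and $2p-3$, with
trivial $T$-action. This proves the claim.

Now use the spectral sequence for $K\to U_n\to U_{n-2}$. By the claim and (S3), $(\Ess H^d(U_n))^T=0$ for $d<D$ other than
$2p-3$ and $2p-2$, because $2(2p-3)\geq D$. The complement of $\Ess$ in $H^d(U_n)^T$ is spanned by classes fixed by $(0,1)$ or by
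$(1,0)$, and these are inflated from a quotient $U_{n-1}$. By induction on $n$, starting from the known case $n=2$, we conclude that
$H^d(U_n)^T=0$ for $0<d<D$ outside the two stated degrees. So the same is true of $H^d(GL_n\F_p)$.

Since $2p-1<D$, the cohomology vanishes in degrees $2p-4$ and $2p-1$. By the universal coefficient theorem, its dimensions in
degrees $2p-3$ and $2p-2$ both equal the $p$-rank of $H^{2p-2}(GL_n\F_p;\Z)$. Part (a) finishes the proof.
\end{proof}

\subsection{Where the gaps close}
The last part adapts the transfer construction of~\cite{S}.

\begin{proof}[Proof of Theorem~\ref{gln}(c)]
Let $r=1$, and let $U_n\to U_3$ be the projection to the top left block. There is a class $z\in H^{2p}(U_3)$ which restricts on
the center to the $p$th power of a polynomial generator: take an Evens norm from the last column subgroup. After projecting to an
eigenspace, we may assume that $T$ acts on $z$ with the same weight as on $y_{12}y_{23}$. Put
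\[ c=y_{12}^{(k-j-1)(p-1)-j}\,y_{23}^{p-1-j}\,z^j. \]
The exponents are nonnegative by hypothesis. The class $c$ is $T$-invariant and has degree $2k(p-1)-2j$, so it defines a class on
the Borel subgroup $U_n\rtimes T$.

Let $J$ be the nilpotent Jordan block, and let $A=\langle1+J,1+J^2\rangle$. This group is elementary abelian, because $n\leq p$.
Both $y_{12}$ and $y_{23}$ are non-nilpotent on $\langle1+J\rangle$, and $z$ is non-nilpotent on $\langle1+J^2\rangle$. Since $H^*(A)$
modulo nilpotents is a domain, $c|_A\neq0$.

The group $A$ fixes exactly one complete flag, and transfers to $A$ from proper subgroups vanish. By the double coset formula, the
transfer of $c$ to $GL_n\F_p$ restricts on $A$ to $c|_A$, and so it is nonzero.

Finally, an even $d>2(p-1)^2$ can be written as $2k(p-1)-2j$ with $0\leq j\leq p-2$ and $k\geq p$.
\end{proof}

\end{document}
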